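# The stable reduction of Lubin–Tate curves and modular curves at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irreducible components and the dual graph of the stable reduction of the Lubin–Tate curve of every full level, over every local field of residue characteristic 2. This is the case excluded from Weinstein's theorem. It gives the stable reduction at 2 of the modular curves $X(2^mN)$. Curves appear that have no analogue in odd residue characteristic. Over $\mathbf Q_2$ the components have genus at most one, apart from two curves of genus two. The proof is purely local.

## 1. Introduction

Let $F$ be a non-archimedean local field with integers $\mathcal O$, uniformizer $\varpi$, valuation $v_F$ and residue field $\mathbf F_q$. Put $k=\overline{\mathbf F}_q$. For $m\ge1$, let $\mathrm{LT}_m$ be a geometric connected component of the height two Lubin–Tate space of full level $\varpi^m$. For $F=\mathbf Q_p$ this is the tube of a supersingular point on $X(p^mN)$.

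### Previous results

Stable models of modular curves of small $p$-power level were found by Deligne–Rapoport, Edixhoven, Bouw–Wewers and Coleman–McMurdy; see [Wei, §1] for the history. Wewers [Wew] computed the Swan conductors on the boundary of $\mathrm{LT}_m$ as a step towards arbitrary level.

Weinstein [Wei] solved the problem **for odd $q$**. Up to purely inseparable maps, the components of positive genus are then $y^q+y=x^{q+1}$ and $y^q-y=x^2$. He constructs affinoids around CM points, and uses the global theorem of Deligne and Carayol to show that they account for all the cohomology.

For even $q$ the known results are partial.

- The components $y^q+y=x^{q+1}$ attached to unramified CM points exist for all $q$ [BW].
- Imai and Tsushima determined the stable model of level $\Gamma_1(\varpi^3)$ and found the curve $y^2+y=x^3$ in it [IT1]. At infinite level they construct this component around a point that is not a CM point [IT2].
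- Tsushima [T] computed the reductions of certain affinoids related to conductor five in equal characteristic.

To my knowledge, the list of components at arbitrary level was not known for any dyadic field, including $\mathbf Q_2$.

### Statement of the results

From now on **$q$ is even**, and $e=v_F(2)\in\{1,2,\dots,\infty\}$. The answer involves two rooted trees with a height function $\kappa$.

**The tree $\mathsf U$** has its vertices at integer heights. The root has $q^3-q$ children, and every other vertex has $q^3$.

**The tree $\mathsf R$** has branches carrying two labels $(d,n)$. From the root issue $q^2-1$ branches, labelled $(2e,\infty)$. At a point of height $\kappa>0$ reached with labels $(d,n)$, put
$$\delta=\min(2\kappa,\kappa+d).$$
The point is a leaf if $\kappa+\delta=n$. Otherwise its number of outgoing branches is the product of those of the following factors that apply.

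- **(R1)** If $\kappa\in\mathbf Z$: the factor $q^2$ if $\kappa\ne d$, and $2q^2$ if $\kappa=d$.
- **(R2)** If $\kappa\in\frac12+\mathbf Z$: the factor $q^2$ if $\kappa<d$, and $q$ if $\kappa>d$. If moreover $n=\infty$ and $2\kappa<d$, a proportion $1-1/q$ of the branches get the new label $d=2\kappa$.
- **(R3)** If $\delta\in\frac12+\mathbf Z$: the factor $q$. If moreover $n=\infty$, a proportion $1-1/q$ of the branches get the new label $n=2\delta$.

Labels are otherwise inherited. At a leaf, $n$ is odd, and $d$ is odd or equal to $2e$.

Now take the ball of radius $m-1$ around a vertex in the Bruhat–Tits tree of $\mathrm{SL}_2(F)$. Build a finite tree $\mathsf T_m$ by attaching the following trees by their roots.

- At each vertex at distance $r$ from the centre, attach the part of $\mathsf U$ of height at most $m-1-r$.
- At the midpoint of each edge whose outer vertex is at distance $r$, attach the subtree of $\mathsf R$ spanned by the root and the leaves with $n\le 2(m-1-r)+1$.

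The vertices of $\mathsf T_m$ are the vertices of the copies of $\mathsf U$, the leaves of the copies of $\mathsf R$, and all other points of valency at least three.

**Theorem 1.** *The stable reduction of $\mathrm{LT}_m$ has dual graph $\mathsf T_m$. The ends of $\mathrm{LT}_m$ correspond to the edges of the Bruhat–Tits tree that leave the ball. At a vertex of a copy of $\mathsf U$ the component is $y^q+y=x^{q+1}$. At a leaf of $\mathsf R$ with labels $(d,n)$ it is the following curve.*

| Labels | Curve | Genus |
|---|---|---|
| $n<3d$, $3\nmid n$ | $y^2+y=x^3$ | $1$ |
| $n\le 3d$, $3\mid n$ | $y^2+y=\alpha(x^{2q+1}+x^{q+2})+\beta x^{q+1}$ | $q$ |
| $n>3d$, $d$ odd | $y^2+y=x^{q+1}$ | $q/2$ |
| $n>3d$, $d=2e$ | $y^2+y=(x+x^2+x^4+\dots+x^{q/2})^3$ | $q/2$ |

*In the second row $\alpha\in\mathbf F_q^\times$ and $\beta\in\mathbf F_q$ depend on the leaf, and $\beta\neq0$ if and only if $n=3d$. All other components are projective lines.*

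**Corollary 2.** *Let $m\ge2$ and let $N\ge3$ be odd. The stable reduction at 2 of the geometrically connected curve $X(2^mN)$ consists of $3\cdot2^{m-1}$ Igusa curves, joined by one tree $\mathsf T_m$ of curves for each supersingular point. Besides projective lines, each tree contains exactly*

- *$18(2^{m-2}-1)$ copies of $y^2+y=x^5$,*
- *$18(2^{m-2}-1)$ copies of $y^2+y=x^5+x^3$,*
- *$3\cdot8^{m-1}-39\cdot2^{m-1}+73$ copies of $y^2+y=x^3$.*

As in [Wei], the thicknesses of the nodes are not computed.

### Method

We do not use CM points. The quotient of the infinite-level curve by a unipotent subgroup is a punctured perfectoid disc, so the whole tower is an *abelian* cover of that disc. We find, for each character and each point, the radius at which the character becomes unramified. A single Gauss valuation on the Fargues–Fontaine curve controls the computation. The boundary $n=3d$ is where a cubic term and a bilinear term have the same size.

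Locating components by the ramification of sheaves on a disc is the strategy of [Wew]. Quotients of the tower by parabolic subgroups were described using the Fargues–Fontaine curve by Hansen [JLH]. The use of Taylor expansions and additive polynomials to locate components is in the spirit of Lehr–Matignon [LM].

## 2. Preliminaries

Stable reduction is unaffected by enlarging an algebraically closed base field. We choose the base field $C\supset F$ so that its tilt $C^\flat$ is spherically complete, with residue field $k$ and valuation $v$ onto $\mathbf R$. Tilting preserves Berkovich spaces and the residue fields of their points, so §§2–6 take place over $C^\flat$. Discs are perfected when necessary, which does not change their étale covers.

### Classes on discs

A *class* is an element of $H^1_{\text{ét}}(-,\mathbf Q_2/\mathbf Z_2)$. A class on a closed disc, a product of closed discs or a circle is *good* if it comes from a class on the reduction. The latter is unique, and we call it the reduction of the class.

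Write $\mathrm{AS}(f)$ for the class of $y^2+y=f$, so that $\mathrm{AS}(f^2)=\mathrm{AS}(f)$. A class on $\mathbf A^1_k$ is *linear* if it equals $\mathrm{AS}(cz)$ for some $c\in k$. The cover defined by a finite group of linear classes is an isogeny of $\mathbf G_a$, so it has genus zero.

A class $L$ on $\mathbf A^1_k$ is linear if and only if its *second difference* $L(z+z')-L(z)-L(z')$ vanishes. Indeed, restricting to the diagonal gives $2L=0$, so $L=\mathrm{AS}(f)$ with $f$ a sum of monomials of odd degree. A leading term $z^i$ with $i>1$ would contribute the non-square $z^{i-1}z'$ to the second difference.

**Lemma 3.**

(a) *A class on a closed disc $D$ is good if and only if it is unramified at the Gauss point. It is zero if and only if it is zero at the Gauss point. A good class vanishes on every residue disc.*

(b) *Let $D(\kappa)$ be concentric closed discs whose radii decrease continuously to $0$ as $\kappa$ increases through an open interval. For a class $L$ on their union, put*
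$$\operatorname{dep}L=\inf\{\kappa: L|_{D(\kappa)}=0\}.$$
*Then $L$ is zero on $D(\kappa)$ for $\kappa>\operatorname{dep}L$, good and nonzero for $\kappa=\operatorname{dep}L$, and not good for $\kappa<\operatorname{dep}L$.*

*Proof.* (a) Let $Y\to D$ be the associated finite étale cover. The ring $\mathcal O(Y)^\circ$ is finite over $\mathcal O(D)^\circ$ and has reduced special fibre, so it is free. If the cover is unramified at the Gauss point, its discriminant is a unit of $\mathcal O(D)$ of norm one. It is therefore a unit of $\mathcal O(D)^\circ$, and the class is good. The other assertions follow.

(b) For $\kappa=\operatorname{dep}L$ the cover splits on one residue disc of $D(\kappa)$. The inertia group at the Gauss point fixes every tangent direction, so it is trivial, and $L$ is good. If $L$ were zero on $D(\kappa)$, it would vanish near the Gauss point, and hence by (a) on a larger disc. Finally, if $L$ were good on a larger disc it would vanish on $D(\kappa)$. ∎

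### Period rings

For a perfectoid $C^\flat$-algebra and an interval $I\subset(0,\infty)$, let $B_I$ be the Fargues–Fontaine ring attached to $F$. It is complete for the Gauss valuations
$$w_\lambda\Big(\sum[c_i]\varpi^i\Big)=\inf_i\,(v(c_i)+i\lambda),\qquad\lambda\in I,$$
where $v$ also denotes the spectral valuation. Frobenius gives $\varphi:B_I\to B_{qI}$. Put $B=B_{(0,\infty)}$. We use two standard facts ([FF, Ch. 4], [FS, §II.2]).

1. For $h=1,2$, the map $X\mapsto\sum_{i\in\mathbf Z}[X^{q^{hi}}]\varpi^{-i}$ identifies the perfected open unit disc with $V_h=B^{\varphi^h=\varpi}$. We call $X$ the *parameter*. In terms of it, the $\mathcal O$-module structure is a formal $\mathcal O$-module law over $\mathbf F_q$.
2. The sequence $0\to F\to B_{[\lambda/q,\lambda]}\xrightarrow{\varphi-1}B_{[\lambda,\lambda]}\to0$ of pro-étale sheaves is exact.

Fix a continuous character $\psi:F\to\mathbf Q_2/\mathbf Z_2$ with $\psi(a)=\frac12\mathrm{Tr}_{\mathbf F_q/\mathbf F_2}(\bar a)$ for $a\in\mathcal O$. For $f\in B_{[\lambda,\lambda]}$, let $\langle f\rangle$ be the pushout by $\psi$ of the $F$-torsor $\varphi r-r=f$. This class is additive in $f$.

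**Lemma 4.** *If $w_\lambda(f)>0$, then $\langle f\rangle=0$. If $w_\lambda(f)\ge0$, then $\langle f\rangle$ is good with reduction $\mathrm{AS}(f_0)$, where $f_0$ is the reduction of the coefficient of $\varpi^0$.*

*Proof.* Write $f$ as a convergent sum of terms $[c]\varpi^i$ with $v(c)+i\lambda\ge w_\lambda(f)$, and solve term by term.

If $v(c)>0$, take $r=-\sum_{l\ge0}[c^{q^l}]\varpi^i$.

If $v(c)\le0$, then $i\ge0$. Take $r=r'\varpi^i$, where $r'$ is a Witt vector over a pro-étale cover with $\varphi r'-r'=[c]$. Comparing valuations modulo each power of $\varpi$ shows that the Teichmüller coefficients of $r'$ have valuation at least $v(c)/q$.

In both cases $w_{\lambda'}(r)\ge(v(c)+i\lambda)/q$ for $\lambda'\in[\lambda/q,\lambda]$, so the solutions can be summed. The Galois cocycle of $r$ is zero in the first case and lies in $\varpi^i\mathcal O$ in the second. Thus $\psi$ sees only the terms with $i=v(c)=0$, and each of them contributes $\mathrm{AS}(\bar c)$. ∎

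### The tower as an abelian cover

Let $G=\mathrm{SL}_2(F)$ and $K_m=\ker(\mathrm{SL}_2(\mathcal O)\to\mathrm{SL}_2(\mathcal O/\varpi^m))$. The perfectoid limit $M$ of the curves $\mathrm{LT}_m$ carries an action of $G$, with $M/K_m=\mathrm{LT}_m$. The determinant description of the tower holds in every residue characteristic ([Wei, §2.7], [BW, §2.10], [SW, §6.4]). After tilting it reads
$$M=\{(x,y)\in V_2^2:\ x\,\varphi y-y\,\varphi x=t\},\qquad t=\sum_i[\tau^{q^i}](-\varpi)^{-i},$$
for a fixed nonzero $\tau\in C^\flat$ with $v(\tau)>0$. Let $N\cong F$ be the unipotent subgroup acting by $y\mapsto y+bx$.

Consider the circle in $V_2$ where the parameter $X$ of $x$ has valuation $s$, and put
$$\lambda=2(q-1)s,\qquad A=\frac{t}{x\,\varphi x}.$$
The term $[X]$ dominates $x$ for $w_{\lambda'}$ whenever $(q^2-1)s/q^2<\lambda'<(q^2-1)s$. So $x$ is a unit of $B_{[\lambda/q,\lambda]}$, and $\varphi x$ is a unit of $B_{[\lambda,\lambda]}$.

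An element $y\in V_2$ is the same as a pair $y_0,y_1\in B_{[\lambda/q,\lambda]}$ with $\varphi y_0=y_1$ and $\varphi y_1=\varpi y_0$ in $B_{[\lambda,\lambda]}$. The determinant condition says $y_0=rx$ and $y_1=r\,\varphi x+t/x$ for some $r$. Both gluing conditions then become $\varphi r-r=A$.

Hence **$M\to V_2\smallsetminus\{0\}$ is an $N$-torsor**. Its pushout $L_a$ by the character $\psi(a\,\cdot)$, for $a\in F$, is given on the circle by
$$L_a=\langle aA\rangle .$$
At a point $\eta$ of the base, the decomposition group $N_\eta$ is the annihilator of the $a$ for which $L_a$ vanishes at $\eta$. The inertia group is the annihilator of the $a$ for which $L_a$ is unramified. The residue curve above $\eta$ is the perfection of the cover defined by the reductions of the unramified $L_a$.

## 3. Leading terms

Let $Q:\mathbf R\to\mathbf R_{>0}$ be the function that is affine on each $[i,i+1]$ and has $Q(i)=q^i$ for $i\in\mathbf Z$. Then $Q(y+1)=qQ(y)$, and
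$$Q(y)\ge1+(q-1)y,\quad\text{with equality exactly for }0\le y\le1. \tag{1}$$
Index the circles by $\nu\in\mathbf R$, where $v(\tau)=2sQ\big(\frac{1-\nu}2\big)$. Put
$$n_a=\nu-2v_F(a).$$

Fix a $C^\flat$-point $x$ of the circle, with parameter $X$. Put $\gamma=X^{q-1}$ and choose compatible real powers of $\gamma$. Define the *weight* as $w_\lambda/((q-1)s)$. Thus $[\gamma]$, $\varpi$ and $2$ have weights $1$, $2$ and $2e$.

The elements of weight $\ge0$ modulo those of weight $>0$ form a Laurent polynomial ring of characteristic two in $T=\varpi/[\gamma^2]$. If $f$ has weight $\ge y$, its *symbol* in weight $y$ is the image of $f/[\gamma^y]$ in this ring. Lemma 4 says that in weight zero, $\langle f\rangle$ reduces to $\mathrm{AS}$ of the constant coefficient of the symbol.

**The symbol of $aA$.** The term $[\tau^{q^i}/X^{q+1}]\varpi^{-i}$ of $t/[X^{q+1}]$ has weight
$$\frac{2Q(i+\frac{1-\nu}2)-(q+1)}{q-1}-2i\ \ge\ -\nu .$$
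By (1), equality holds exactly when $|i-\nu/2|\le\frac12$. With $n=n_a$, it follows that $aA$ has weight $-n$ and symbol
$$\begin{cases}\sigma T^{-i}&\text{if } |n-2i|<1,\\ \sigma T^{-j}+\sigma^qT^{-j-1}&\text{if } n=2j+1.\end{cases}\tag{2}$$
Here $\sigma=\bar a\sigma_1\in k^\times$, where $\bar a\in\mathbf F_q^\times$ is the leading coefficient of $a$. For $\nu=2i$ the element $\sigma_1$ is the residue of $\tau^{q^i}/X^{q+1}$. For $\nu=2i+1$ it is the residue of $\tau^{q^i}/X^2$. We write $\sigma'$ for either of $\sigma,\sigma^q$ when the choice is immaterial.

**Increments.** Let $D(0,\kappa)\subset V_2$ be the subgroup of those $h$ whose parameter $H$ satisfies $v(H)\ge sQ(\kappa)$. For $\kappa>0$, the translate $D(x,\kappa)=x+D(0,\kappa)$ is a closed disc inside the circle. We say that it has *height* $\kappa$. Put
$$u=h/x,\qquad u_*=\varphi h/\varphi x,\qquad S=u+u_* .$$
The term involving $H^{q^l}$ occurs in $u$ for even $l$ and in $u_*$ for odd $l$. It has weight $(Q(\kappa+l)-1)/(q-1)-l$. By (1) this is $\ge\kappa$, with equality exactly when $0\le\kappa+l\le1$. For a suitable $\mathbf F_q$-linear coordinate $z$ on the reduction of $D(0,\kappa)$, the symbols in weight $\kappa$ are therefore
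$$(u,u_*)\ \mapsto\ \begin{cases}(zT^i,\ 0)&2i<\kappa<2i+1,\\ (0,\ zT^i)&2i-1<\kappa<2i,\\ (zT^i,\ z^qT^i)&\kappa=2i,\\ (z^qT^i,\ zT^{i+1})&\kappa=2i+1.\end{cases}\tag{3}$$
For integral $\kappa$, the coordinate $z$ is the residue of $H^{q^{-\kappa}}/X$. The symbols (2) and (3) do not change when $x$ moves within its residue disc.

The class of a constant is zero, so on $D(x,\kappa)$ we have
$$L_a(x+h)=\Big\langle\frac{aA}{(1+u)(1+u_*)}\Big\rangle=\big\langle aA\,(-S+(u^2+uu_*+u_*^2)-S^3+\cdots)\big\rangle. \tag{4}$$
The omitted terms have degree at least four in $u,u_*$, or have degree three and are divisible by 2.

Write $\operatorname{dep}(L_a,x)\ge0$ for the depth of $L_a$ with respect to the discs $D(x,\kappa)$, $\kappa>0$. The linear term
$$\ell_a(h)=-\langle aAS\rangle$$
is an additive class on all of $V_2$, and $\ell_a(h)=\ell_1(ah)$. By (4), $L_a-\ell_a$ is good at height $n_a/2$ and zero at greater heights.

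## 4. The skeleton and the special discs

Call a residue disc of a circle *special* if $\nu$ is an even integer and $\sigma_1\in\mathbf F_q$, or if $\nu$ is an odd integer and $\sigma_1\in\mathbf F_{q^2}$. By the formulas for $\sigma_1$, each circle with $\nu\in\mathbf Z$ has exactly $q^2-1$ special residue discs.

**Proposition 5.**

(a) *If $n_a<0$, then $L_a$ vanishes on the circle. If $n_a=0$, it is good, with reduction $\mathrm{AS}(\bar az^{-q-1})$ in a coordinate independent of $a$. If $n_a>0$, it is ramified at the Gauss point of the circle.*

(b) *Let $n_a>0$. On a special residue disc, $\operatorname{dep}(L_a,x)<n_a$. On any other residue disc, $\operatorname{dep}(L_a,x)=n_a$, and the reduction at that height is linear.*

*Proof.* The first two assertions of (a) follow from Lemma 4 and the computation of (2), with $X$ a variable.

At height $n=n_a>0$ only the linear term of (4) matters. By (2) and (3) its reduction is
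$$\mathrm{AS}(\sigma z),\qquad \mathrm{AS}(\sigma(z+z^q)),\qquad \mathrm{AS}(\sigma z^q+\sigma^qz)$$
for $n$ non-integral, even and odd respectively. The first is nonzero. The second vanishes exactly when $\sigma\in\mathbf F_q$, and the third exactly when $\sigma\in\mathbf F_{q^2}$. This proves (b).

A class unramified at the Gauss point of the circle vanishes on all but finitely many residue discs. So (b) gives the rest of (a). ∎

Let $\Sigma\subset M$ be the preimage of the line formed by the Gauss points of the circles. On this line
$$N_\eta=\varpi^{-\lfloor\nu/2\rfloor}\mathcal O .$$
Thus $\Sigma$ is a $(q+1)$-regular tree, with vertices over $\nu\in2\mathbf Z$. The residue curve at a vertex is $y^q+y=x^{q+1}$. All other points of $M$ of positive genus lie over special residue discs.

For the Gauss point $\eta$ of a disc, let $W_\eta$ be that disc. For the Gauss point of a circle, let $W_\eta$ be the annulus $\{\nu\le\nu(\eta)\}$, which is topologically simply connected. By Lemma 3 and Proposition 5, $L_a$ vanishes at $\eta$ if and only if it vanishes on $W_\eta$. So each component of the preimage of $W_\eta$ contains exactly one point over $\eta$, and this is its only boundary point. It follows that **$M$ is a tree**: any two points are joined by a unique arc. It retracts onto $\Sigma$ with compact fibres.

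## 5. One character on a special disc

In this section and the next, $x$ lies in a special residue disc.

### The invariant $d$

Let $D_1(y)\subset V_1$ be the closed disc of those $g$ for which $g/(x\,\varphi x)$ has weight $\ge y$. The computation of (2) shows that each nonzero coefficient of the symbol of $g/(x\,\varphi x)$ is a coordinate on the perfect reduction of $D_1(y)$. For even $y$ this symbol is $\zeta T^{y/2}$, which defines a coordinate $\zeta$.

Define an additive class on $V_1$ by
$$\chi_a(g)=\big\langle aA\,g/(x\,\varphi x)\big\rangle .$$
Its depth is taken with respect to the discs $D_1(y)$, $y\in\mathbf R$. That of $\ell_a$ is taken with respect to the $D(0,\kappa)$, $\kappa\in\mathbf R$. Multiplication by $\varpi$ shifts both indices by 2. Hence
$$\rho(x)=n_a-\operatorname{dep}\ell_a,\qquad d(x)=\min(2e,\ n_a-\operatorname{dep}\chi_a)$$
are independent of $a\ne0$. They may be infinite. By Proposition 5, $\rho(x)>0$.

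**Lemma 6.**

(a) *We have $\operatorname{dep}\ell_a\le\operatorname{dep}\chi_a$. If the inequality is strict, then $\operatorname{dep}\chi_a$ is an even integer, and the reduction of $\chi_a$ there is $\mathrm{AS}(\beta\zeta)$ with $\beta\in\mathbf F_q^\times$.*

(b) *If $\nu$ is even then $d(x)=0$. If $\nu$ is odd then $d(x)>0$.*

(c) *The function $\min(d,2\kappa)$ is constant on $D(x,\kappa)$.*

(d) *Suppose $\kappa\in\frac12+\mathbf Z$, $0<\kappa<e$ and $d(x)\ge2\kappa$. Then $\rho>2\kappa$ on exactly $q$ residue discs of $D(x,\kappa)$. On one of them $d>2\kappa$, and on the others $d=2\kappa$.*

*Proof.* (a) Up to sign, $\ell_a$ is the pullback of $\chi_a$ under $h\mapsto x\,\varphi h+h\,\varphi x$. This map sends $D(0,y)$ to $D_1(y)$. By (3), its reduction is an isomorphism of perfect lines unless $y$ is even, in which case it is $\zeta=z+z^q$. The class $\mathrm{AS}(\beta(z+z^q))$ vanishes exactly when $\beta\in\mathbf F_q$.

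(b) The class $\chi_a$ is good on $D_1(n_a)$. For even $\nu$ its reduction is $\mathrm{AS}(\sigma\zeta)\neq0$. For odd $\nu$ its reduction is zero, by (a) and the inequality $\rho(x)>0$.

(c) Replacing $x$ by $x+h$ multiplies the argument of $\langle\ \rangle$ in $\chi_a$ by
$$(1+u)^{-2}(1+u_*)^{-2}=1+S^2+(\text{weight}\ge\min(3\kappa,\kappa+2e)).$$
So $\chi_a$ changes by a class of depth at most $n_a-\min(2\kappa,2e)$.

(d) Here $\nu$ is odd, so $y=n_a-2\kappa$ is even. Let $\mathrm{AS}(c\zeta)$ be the reduction of $\chi_a$ on $D_1(y)$. By the last display, (2) and (3), the reduction at $x+h$ is $\mathrm{AS}((c+\sigma'z^2)\zeta)$. As in (a), $\rho(x+h)>2\kappa$ exactly when $c+\sigma'z^2\in\mathbf F_q$. Moreover $d(x+h)>2\kappa$ exactly when $c+\sigma'z^2=0$. ∎

For $D=D(x,\kappa)$ define
$$\delta(D)=\min(2\kappa,\kappa+d(x)),$$
$$p(D)=\begin{cases}2q^2&\kappa\in\mathbf Z,\ \kappa=d(x),\\ q^2&\kappa\in\mathbf Z,\ \kappa\ne d(x),\\ q&\kappa\in\frac12+\mathbf Z,\ \kappa<d(x),\\ 1&\text{otherwise.}\end{cases}$$
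By Lemma 6(c), these depend only on $D$. For $n=n_a>0$, the equation $\kappa+\delta(D(x,\kappa))=n$ has the unique solution
$$\kappa_0=\max\Big(\frac n3,\ \frac{n-d(x)}2\Big).$$

### The main computation

**Proposition 7.** *Let $n=n_a>0$ and $d=d(x)$.*

(a) *We have $\operatorname{dep}(L_a,x)\ge\kappa_0$. If the inequality is strict, the reduction of $L_a$ at its depth is linear.*

(b) *Let $D=D(x,\kappa')$ with $\kappa'<\kappa_0$, and suppose $\operatorname{dep}(L_a,x)\le n-\delta(D)$. Then this inequality holds at every point of $D$. It is strict on exactly $p(D)$ residue discs of $D$, and is an equality elsewhere.*

(c) *Suppose $\operatorname{dep}(L_a,x)=\kappa_0$. Up to a linear class, the reduction of $L_a$ is*
$$\begin{array}{ll}\mathrm{AS}(\sigma'z^3)&\text{if } n<3d,\ 3\nmid n,\\ \mathrm{AS}(\sigma z^{2q+1}+\sigma^qz^{q+2})&\text{if } n<3d,\ 3\mid n,\\ \mathrm{AS}(\sigma z^{2q+1}+\sigma^qz^{q+2}+\beta z^{q+1})&\text{if } n=3d,\\ \mathrm{AS}(\beta z^{q+1})&\text{if } n>3d,\ d<2e,\end{array}$$
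*with $\beta\in\mathbf F_q^\times$. If $n>3d$ and $d=2e$, its second difference is $\mathrm{AS}(czz')$ with $c\ne0$.*

*Proof.* For $\kappa\ge\kappa'>0$, consider on $D(0,\kappa)\times D(0,\kappa')$ the class
$$\Delta(h,h')=L_a(x+h+h')-L_a(x+h)-L_a(x+h').$$
Let $u',u_*',S',z'$ refer to $h'$. By (4),
$$\Delta=\chi_a(h\,\varphi h'+h'\varphi h)+\langle2aA(uu'+u_*u_*')\rangle+\langle aA(SS'^2+S^2S')\rangle+\cdots. \tag{5}$$
The omitted terms have weight $>\kappa+2\kappa'-n$, and $h\,\varphi h'+h'\varphi h$ lies in $D_1(\kappa+\kappa')$. The first two terms, which we call bilinear, vanish if $\kappa+\kappa'>n-d$. The remaining terms vanish if $\kappa+2\kappa'>n$. So $\Delta=0$ for $\kappa=\kappa'>\kappa_0$. This proves the second assertion of (a).

Now suppose that
$$\kappa'\le\kappa_0,\qquad \kappa=n-\delta(D(x,\kappa')),\qquad \operatorname{dep}(L_a,x)\le\kappa .$$
Then $\kappa\ge\kappa_0$, $\kappa+2\kappa'\ge n$ and $\kappa+\kappa'\ge n-d$, so $\Delta$ is good. The cubic term contributes only if $\kappa'\le d$. The bilinear terms contribute only if $\kappa'\ge d$. We compute each contribution in the form $\mathrm{AS}(\Phi)$.

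*The bilinear terms.* Assume $\kappa'\ge d$, and put $y=\kappa+\kappa'=n-d$. Since $L_a-\ell_a$ is good at height $n/2$,
$$\operatorname{dep}\ell_a\le\max(\kappa,n/2)<y .$$

If $d<2e$, the second term of (5) vanishes and $\operatorname{dep}\chi_a=y$. By Lemma 6(a), $y$ is even and $\chi_a$ reduces to $\mathrm{AS}(\beta\zeta)$ with $\beta\in\mathbf F_q^\times$. Here $\zeta$ is the coefficient of $T^{y/2}$ in the symbol of $uu_*'+u'u_*$. By (3),
$$\Phi=\beta zz'\quad(\kappa'\notin\mathbf Z),\qquad \Phi=\beta(z^qz'+zz'^q)\quad(\kappa'\in\mathbf Z). \tag{6}$$

If $d=2e$, then $n$ and $y$ are odd, so the first term of (5) vanishes by Lemma 6(a). Apply (2) to $2a$, for which $n_{2a}=y$. Since $\kappa+\kappa'$ is odd, either both heights fall under the same one of the first two lines of (3), or they are integers of opposite parity. Hence
$$\Phi=czz'\quad(\kappa'\notin\mathbf Z),\qquad\Phi=c_1z^qz'+c_2zz'^q\quad(\kappa'\in\mathbf Z), \tag{7}$$
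with $c,c_1,c_2\neq0$.

In both cases $d$ is an integer.

*The cubic term, for $\kappa>\kappa'$.* Assume $\kappa'\le d$. Then $n$ is odd and $\kappa+2\kappa'=n$. Only $aASS'^2$ has weight zero. By (2) and (3),
$$\Phi=\begin{cases}\sigma'zz'^2&\kappa'\notin\frac12\mathbf Z,\\ \sigma'(z+z^q)z'^2&\kappa'\in\frac12+\mathbf Z,\\ (\sigma z^q+\sigma^qz)(z'+z'^q)^2&\kappa'\text{ even},\\ \sigma zz'^{2q}+\sigma^qz^qz'^2&\kappa'\text{ odd}.\end{cases}\tag{8}$$
For example, in the first line write $\kappa=2i+\epsilon$ and $\kappa'=2i'+\epsilon'$ with $|\epsilon|,|\epsilon'|<1$. Then $\epsilon+2\epsilon'$ is an odd integer, hence $\pm1$. So $i+2i'=(n\mp1)/2$, and exactly one term of (2) contributes.

*Proof of (b).* Here $\kappa>\kappa_0>\kappa'$. Using $\mathrm{AS}(z^qf)=\mathrm{AS}(zf^{1/q})$, write the reduction of $\Delta$ as $\mathrm{AS}(zP(z'))$. Then $P$ is an additive polynomial with exponents in $2^{\mathbf Z}$. Each of its fibres has cardinality equal to the ratio of its largest exponent to its smallest.

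For (6) and (7) the ratios are $1$ and $q^2$. For (8) they are $1,q,q^2,q^2$. If $\kappa'=d$, both contributions are present. The largest exponent is then $2q$, which occurs only in (8). The smallest is $1/q$, which occurs only in (6) or (7). So in every case the ratio is $p(D)$.

The reduction of $L_a$ on $D(x,\kappa)$ is linear, say $\mathrm{AS}(cz)$. On $D(x+h',\kappa)$ the class $L_a$ is therefore good, with reduction $\mathrm{AS}((c+P(z'))z)$. This vanishes for exactly $p(D)$ values of $z'$.

*Proof of (c) and the rest of (a).* Suppose $\operatorname{dep}(L_a,x)\le\kappa_0$, and take $\kappa=\kappa'=\kappa_0$.

The cubic term contributes when $n\le3d$. Then $\kappa_0=n/3$, and the contribution is the second difference of $\mathrm{AS}(f)$, where $f$ is the constant coefficient of the symbol of $aAS^3$. If $3\nmid n$, then $\kappa_0=2i\pm\frac13$ and $f=\sigma'z^3$. If $n=3(2i+1)$, then $f$ is the constant coefficient of
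$$(\sigma T^{-3i-1}+\sigma^qT^{-3i-2})(z^qT^i+zT^{i+1})^3,$$
which is $\sigma z^{2q+1}+\sigma^qz^{q+2}$.

The bilinear terms contribute when $n\ge3d$, and then $\kappa_0=y/2$. If $d<2e$, this is an integer, and (6) is the second difference of $\beta z^{q+1}$. If $d=2e$, then $n\ne3d$, the height $\kappa_0$ is not an integer, and (7) gives $czz'$.

In all cases $\Delta\ne0$. So $L_a$ is nonzero on $D(x,\kappa_0)$, which proves (a). The second difference determines the reduction up to a linear class, which proves (c). ∎

Let $\mathcal T_a$ be the set of discs $D=D(x,\kappa)$ in our special residue disc such that
$$\kappa+\delta(D)\le n_a,\qquad \operatorname{dep}(L_a,x)\le n_a-\delta(D).$$
Call $D$ *terminal* if the first inequality is an equality. The second condition does not depend on the centre $x$. For terminal $D$ it says that $L_a$ is good on $D$, and otherwise we apply Proposition 7(b).

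The set $\mathcal T_a$ is closed under passing to larger discs. By spherical completeness it is also closed under decreasing intersections. A residue disc of a non-terminal $D\in\mathcal T_a$ contains members of $\mathcal T_a$ exactly when the second inequality is strict on it. We conclude:

> $\mathcal T_a$ is a finite tree with $p(D)$ outgoing directions at each non-terminal $D$. Its leaves are the terminal discs. These are exactly the discs on which $L_a$ is good with non-linear reduction.

## 6. All characters together

Put $\mathcal T=\bigcup_a\mathcal T_a$. The points of $M$ of positive genus over our residue disc are those above discs that are terminal for some $a$. Let
$$\mathcal T_\infty=\{D:\ \rho\ge\delta(D)\text{ on }D\}.$$
Since $L_a-\ell_a$ is good at heights $\ge n_a/2$,
$$\text{if } n_a\ge2\delta(D),\text{ then }\quad D\in\mathcal T_a\iff D\in\mathcal T_\infty . \tag{9}$$
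In particular $\mathcal T_\infty$ has $p(D)$ outgoing directions at each of its points.

**Proposition 8.** *Let $\omega\in\Sigma$ lie over the circle $\nu\in\mathbf Z$. The convex hull of $\omega$ and the points of positive genus retracting to $\omega$ is $\mathsf U$ for even $\nu$, and $\mathsf R$ for odd $\nu$. The residue curves are the perfections of the curves in Theorem 1.*

### Proof for even $\nu$

Here $\delta(D)$ is the height of $D$, and $\kappa_0=n_a/2$. By (9), $\mathcal T_a$ is $\mathcal T_\infty$ truncated at height $n_a/2$. Hence on a disc of $\mathcal T_\infty$ of height $\kappa$, the class $L_a$ is zero, good and nonzero, or not good, according as $n_a<2\kappa$, $n_a=2\kappa$ or $n_a>2\kappa$.

Let $\kappa$ be an integer and $n_a=2\kappa$. Because $\ell_a(h)=\ell_1(ah)$, the class $\ell_a$ reduces to $\mathrm{AS}(\bar acz)$ with $c$ independent of $a$. By (2) and (3), the quadratic term of (4) reduces to $\mathrm{AS}(\bar a\sigma_1z^{q+1})$. For even $\kappa$ there is also a term $\sigma(z^2+z^{2q})$, but its class is zero since $\sigma\in\mathbf F_q$.

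The residue curve is therefore $y^q+y=\sigma_1z^{q+1}+cz$. Translating and rescaling $z$ shows that it is isomorphic to $y^q+y=x^{q+1}$.

At each integer height, including height zero, every outgoing direction has $q$ lifts to a given point of $M$. At other heights it has one. This gives $(q^2-1)q$ branches at $\omega$ and $q^3$ at each later vertex, which is the tree $\mathsf U$.

### Proof for odd $\nu$

Now $d(x)>0$. So $\delta(D)$ exceeds the height of $D$, and $\kappa_0<n_a/2$.

**Step 1: comparing characters.** Let $n_a>0$. At the height $n_a/2\in\frac12+\mathbf Z$, the quadratic term of (4) reduces to
$$\mathrm{AS}(\sigma'z^2)=\mathrm{AS}(\bar a^{1/2}c_0z),$$
where $c_0\ne0$ depends only on $n_a$ and the residue disc. Comparing with $\operatorname{dep}\ell_a=n_a-\rho(x)$ gives three cases.

1. If $n_a>2\rho(x)$, then $\operatorname{dep}(L_a,x)=n_a-\rho(x)>n_a/2$.
2. If $n_a<2\rho(x)$, then $\operatorname{dep}(L_a,x)=n_a/2$, with reduction $\mathrm{AS}(\bar a^{1/2}c_0z)$.
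3. If $n_a=2\rho(x)$, then $L_a$ is good at height $n_a/2$, with reduction $\mathrm{AS}((\bar ac+\bar a^{1/2}c_0)z)$ for some $c\ne0$ independent of $a$. This vanishes for at most one $\bar a\in\mathbf F_q^\times$.

Call $a$ *exceptional at $x$* if $\operatorname{dep}(L_a,x)<n_a/2$. The exceptional elements, if there are any, thus form a single coset of $1+\varpi\mathcal O$, and they satisfy $n_a=2\rho(x)$.

If $D\in\mathcal T_a$ and $n_a<2\delta(D)$, then $a$ is exceptional throughout $D$. So $\rho=n_a/2$ on $D$, and $D\notin\mathcal T_\infty$. By (9), every disc of $\mathcal T\smallsetminus\mathcal T_\infty$ arises in this way. Give such a disc the label $n=n_a=2\rho$. Give the discs of $\mathcal T_\infty$ the label $n=\infty$.

For every $D=D(x,\kappa)\in\mathcal T$ we now have
$$\kappa<\rho(x),\qquad \kappa+\delta(D)\le2\rho(x). \tag{10}$$

**Step 2: the branching of $\mathcal T$.** Let $D\in\mathcal T_\infty$ and $\delta=\delta(D)$. The elements $a$ with $n_a>2\delta$ all give the $p(D)$ directions of $\mathcal T_\infty$, on which $\rho>\delta$.

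Elements with $n_a=2\delta$ exist only if $\delta\in\frac12+\mathbf Z$. Such an $a$ gives the $p(D)$ directions on which it is exceptional, and there $\rho=\delta$. By Step 1 these sets of directions depend only on $\bar a$, and they are disjoint for distinct $\bar a$. So there are $(q-1)p(D)$ further directions, all labelled $n=2\delta$.

Next let $D\in\mathcal T_a\smallsetminus\mathcal T_\infty$. Any $b$ with $D\in\mathcal T_b$ is exceptional on $D$, so $b\in a(1+\varpi\mathcal O)$. If $D$ is terminal, it is therefore a leaf of $\mathcal T$.

Otherwise put $\mu=n_a-\delta(D)$, and apply case 2 to $L_b-L_a=L_{b-a}$. We find that $D\in\mathcal T_b$ exactly when $n_{b-a}\le2\mu$. Two such elements $b,b'$ give the same directions if $n_{b-b'}<2\mu$, and disjoint sets of directions if $n_{b-b'}=2\mu$. The second case occurs exactly when $\delta(D)\in\frac12+\mathbf Z$, and then there are $q$ such sets.

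Thus at each non-terminal $D$, the tree $\mathcal T$ has $p(D)$ directions times the factor in (R3). The label $n$ obeys (R3).

**Step 3: the label $d$.** Give $D(x,\kappa)\in\mathcal T$ the label $d(x)$ if $d(x)<\min(2\kappa,\rho(x))$, and the label $2e$ otherwise. On $\mathcal T_\infty$, the inequality $d(x)<2\kappa$ implies $d(x)<\delta(D)\le\rho(x)$. Off $\mathcal T_\infty$, the function $\rho$ is constant on each disc. So by Lemma 6(c) the label does not depend on the centre.

By (10), either the label equals $d(x)$ or both exceed $\kappa$. We may therefore use the label in place of $d(x)$ in $\delta(D)$, in $p(D)$ and in the case distinction of Proposition 7(c).

Along the path towards $x$, the label changes only if $d(x)<\min(2e,\rho(x))$, and then it changes at height $d(x)/2$. In that case $d(x)$ is odd by Lemma 6(a), and the direction taken lies in $\mathcal T_\infty$. Conversely, let $D\in\mathcal T_\infty$ have height $\kappa\in\frac12+\mathbf Z$ and label greater than $2\kappa$. Then Lemma 6(d) applies, and exactly $q-1$ of the $q$ directions get the label $2\kappa$. This is the labelling rule in (R2).

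**Step 4: lifting to $M$.** For $D=D(x,\kappa)\in\mathcal T$ we claim that
$$L_a|_D=0\iff n_a<2\kappa .$$
If $n_a<2\kappa$, this follows from (10) and case 2, or from Proposition 5 when $n_a<0$. If $n_a\ge2\kappa$ and $a$ is not exceptional, then $\operatorname{dep}(L_a,x)\ge n_a/2\ge\kappa$. If $a$ is exceptional, then $\operatorname{dep}(L_a,x)\ge\kappa_0\ge\kappa$ by Proposition 7(a) and (10). This proves the claim.

Along $\mathcal T$, the decomposition group therefore drops by index $q$ at each height in $\frac12+\mathbf Z$, and nowhere else. Multiplying this factor $q$ with $p(D)$ gives (R1) and (R2). There are $q^2-1$ special discs, so the convex hull is $\mathsf R$.

**Step 5: the residue curves.** Let $D$ be terminal for $a$, of height $\kappa_0$. By Step 1, the reductions of the good classes $L_b$ on $D$ are generated by the reduction $\bar L$ of $L_a$ together with the classes $\mathrm{AS}(\bar b^{1/2}c_0z)$ for $n_b=2\kappa_0$. The latter exist only if $2\kappa_0$ is an odd integer. This happens exactly when $n>3d$ and $d=2e$.

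In the other cases the residue curve is the double cover given by Proposition 7(c). Translating $z$ by $z'$ changes this class by $\mathrm{AS}(zP(z'))$, with $P$ a nonzero additive polynomial. So a translation removes the unspecified linear class. Rescaling $z$ then gives the first and third rows of the table. For the second row substitute $z=\sigma x$. Since $\sigma\in\mathbf F_{q^2}^\times$, the new coefficients $\sigma^{2q+2}$ and $\beta\sigma^{q+1}$ lie in $\mathbf F_q$.

Finally let $n>3d$ and $d=2e$. Then $n_{2a}=2\kappa_0$, so $2\bar L$ is one of the nonzero linear classes just listed. Rescale $z$ so that $2\bar L=\mathrm{AS}(z)$. The linear classes are then $\mathrm{AS}(cz)$ for $c\in\mathbf F_q$. They define the cover $x^q+x=z$.

Restricting the second difference of $\bar L$ to the diagonal shows that it is exactly $\mathrm{AS}(zz')$. This is also the second difference of the Artin–Schreier–Witt class of $(z,0)$. After a translation, $\bar L$ equals that class, whose equations are
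$$w^2+w=z,\qquad y^2+y=wz .$$
On the cover $x^q+x=z$ we may take $w=x+x^2+\dots+x^{q/2}$. We obtain $y^2+y=w^3+w^2$, and a translation of $x$ removes the term $w^2$. Modulo Artin–Schreier equivalence $w^3$ has degree $q+1$, so the genus is $q/2$. ∎

## 7. Finite level: proof of Theorem 1

So far only $N$ has acted. To descend to $M/K_m$ we need the action of $G$.

**$\Sigma$ is the Bruhat–Tits tree.** By §4, $\Sigma$ is the union of the closed subsets of $M$ homeomorphic to $\mathbf R$. So $G$ preserves it. The action has no inversions, because $G$ is perfect. It has no fixed vertex, because $N$ has none.

Let $I\subset G$ be an Iwahori subgroup. The subgroups containing $I$ are $I$, two maximal compact subgroups $K,K'$, and $G$. Choose vertices fixed by $K$ and by $K'$ at minimal distance from each other. A vertex strictly between them would have stabilizer $I$, which would fix two of its neighbours. This is impossible, since the stabilizer of a vertex in $N$ permutes $q$ of its $q+1$ neighbours transitively. So the two vertices are adjacent. As $[K:I]=[K':I]=q+1$, this identifies $\Sigma$ equivariantly with the Bruhat–Tits tree.

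On each edge, the point with odd $\nu$ is the only interior point to which points of positive genus retract. These points are thus permuted by $G$, and we take them as the midpoints.

**The level of a point.** Let $\xi\in M$ have positive genus and retract to $\omega\in\Sigma$. Define its *level* $j$ to be its height if it lies in a copy of $\mathsf U$, and $(n-1)/2$ if it is a leaf of $\mathsf R$.

The level can be read off from the topology and the genus function, so it is $G$-invariant. In $\mathsf U$, the arc from $\omega$ to $\xi$ contains $j+1$ points of positive genus. In $\mathsf R$, the part labelled $n=\infty$ consists of the points with infinitely many leaves beyond them. By (R3), the arc from $\omega$ to $\xi$ contains exactly $j+1$ points at which a branch of $\mathsf R$ leaves this part.

For a conjugate $N'\cong F$ of $N$, write $N'_\omega$ for the stabilizer of $\omega$ in $N'$.

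**Lemma 9.** *The group $\varpi^{j+1}N'_\omega$ fixes $\xi$ and acts trivially on its residue field. The image of $\xi$ in $M/\varpi^jN'_\omega$ has genus zero.*

*Proof.* By the invariance of $j$ we may assume $N'=N$. The character $\psi(a\,\cdot)$ is trivial on $\varpi^iN_\omega$ exactly when $\lfloor n_a/2\rfloor<i$. By §§4 and 6, every $L_a$ that is unramified at the image of $\xi$ has $\lfloor n_a/2\rfloor\le j$. Those with $\lfloor n_a/2\rfloor<j$ have zero or linear reduction. ∎

Let $r_0\in\frac12\mathbf Z$ be the distance from $\omega$ to the vertex fixed by $\mathrm{SL}_2(\mathcal O)$, and put $r=\lceil r_0\rceil$. In a suitable basis of $\mathcal O^2$, the upper and lower unipotent subgroups $N^\pm$ satisfy
$$N^+_\omega=\varpi^r\mathcal O,\qquad N^-_\omega=\varpi^{-\lfloor r_0\rfloor}\mathcal O .$$

If $j+r\ge m$, then $K_m\supset\varpi^jN^+_\omega$. By Lemma 9 the image of $\xi$ in $\mathrm{LT}_m$ has genus zero.

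Suppose $j+r\le m-1$. By the Iwahori factorization, $K_m$ is generated by $N^+(\varpi^m\mathcal O)$, by $N^-(\varpi^m\mathcal O)$, and by the matrices
$$\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}^{-1}=\begin{pmatrix}1-b&b\\-b&1+b\end{pmatrix},\qquad b\in\varpi^m\mathcal O .$$
The conjugating matrix fixes $\omega$, so each generator lies in a group $\varpi^{j+1}N'_\omega$. By Lemma 9, $K_m$ fixes $\xi$ and acts trivially on its residue field.

That residue field is therefore purely inseparable over the residue field of the image of $\xi$ in $\mathrm{LT}_m$. So the residue curve at level $m$ is a Frobenius twist of the curve found in §6. The list in Theorem 1 is stable under Frobenius twists.

The points with $j+r\le m-1$ span the tree $\mathsf T_m\subset M$. The group $K_m$ fixes this tree pointwise, so it embeds in $\mathrm{LT}_m$. Its image contains every point of positive genus.

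The space $\mathrm{LT}_m$ has no loops. Indeed, arcs lift along $M\to M/K_m$. Two different arcs from a point to the central vertex would lift to two different arcs in $M$ with the same endpoints, because the central vertex has only one preimage.

Finally, the retraction $M\to\Sigma$ is proper, so the ends of $\mathrm{LT}_m$ are those of $\Sigma/K_m$. This quotient is the ball of radius $m$ with one ray attached at each boundary vertex.

The stable reduction is read off from the convex hull of the ends and the points of positive genus. Its components are the residue curves at the points of positive genus or valency at least three (see [BPR]). This proves Theorem 1. ∎

## 8. The genus, and modular curves

Fix $n=2j+1$, and consider the subtree of $\mathsf R$ spanned by the root and the leaves with this label. Multiply the branching numbers along the path to a leaf of genus $g$. In the first three rows of the table:

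- the factors from (R3) and from Step 4 contribute $(q-1)q^j$;
- the root and the factors $p(D)$ contribute $(q^2-1)q^{n-1}/g$.

In the last row the first quantity is divided by $q$ and the second is multiplied by $q$. In a finite rooted tree, the reciprocals of the products along the paths to the leaves sum to one. So the leaves with label $n$ have total genus
$$(q-1)(q^2-1)q^{3j}.$$
The tree $\mathsf U$ has $(q^3-q)q^{3(j-1)}$ vertices of height $j\ge1$, and all its vertices have genus $q(q-1)/2$. Summing over $\mathsf T_m$ gives
$$g(\mathrm{LT}_m)=1+\tfrac12(q+1)q^{m-1}(q^{2m-1}-2). \tag{11}$$

*Proof of Corollary 2.* By [KM, Theorem 13.7.6], the Katz–Mazur model of $X(2^mN)$ reduces to $3\cdot2^{m-1}$ Igusa curves. They all pass through every supersingular point and are disjoint elsewhere. By the Serre–Tate theorem, the tube of each supersingular point is $\mathrm{LT}_m$ for $F=\mathbf Q_2$.

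Take $q=2$ and $e=1$ in Theorem 1, so that $d\in\{1,2\}$. Every curve of positive genus is $y^2+y=x^3$, except in the second row of the table, which occurs only for $n=3$. There the term $x^{q+2}=x^4$ is a linear class, and a translation removes it. We obtain $y^2+y=x^5+x^3$ for $d=1$, and $y^2+y=x^5$ for $d=2$.

The paths to leaves with $n=3$ branch three ways at the root and four ways at height $\frac12$. So $\mathsf R$ has twelve such leaves, six for each value of $d$. They occur in $\mathsf T_m$ over the $3(2^{m-2}-1)$ edges with $r\le m-2$. Subtracting their total genus from (11) gives the number of elliptic components. ∎

**Independent checks.** The following comparisons are not used in the proofs.

1. Wewers' ramification filtration [Wew, Proposition 3.1] gives, in his notation, $\sum_{\sigma\ne1}\#h(\sigma)=1-q^{2m}$ at each of the $(q+1)q^{m-1}$ ends. The Riemann–Hurwitz formula then gives exactly (11), for all $q$ and $m$.
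2. For $N=3$ there is one supersingular point. The Igusa curves of level 4 and 8 have genus 1 and 9. Corollary 2 gives $g(X(12))=19+6=25$ and $g(X(24))=109+2\cdot36+12\cdot9=289$, the classical values.
3. The part of $\mathsf R$ with $n=1$ has $q^2-1$ branches, each leading to $q-1$ copies of $y^2+y=x^3$. This matches the configuration found in [IT1].
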